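\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\dd}{\mathrm d}
\newcommand{\ed}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mon}{\mathfrak m}

\begin{document}
\title{Stretched exponential suppression of transport in the disordered nonlinear Schr\"odinger chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the disordered nonlinear Schr\"odinger chain at positive density, with coupling and anharmonicity of size at most $\eps$, and we study the transport of its conserved action (or particle number).
The conductivity has been predicted to be of order $\exp(-C\ln^3(1/\eps))$.
We show that transport is in fact suppressed by a stretched exponential, for every bounded non-degenerate law of the disorder.
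For the Hamiltonian dynamics, the Green-Kubo conductivity at time $\exp(\eps^{-a})$ is at most $\exp(-c\eps^{-a})$, for every $a<1/3$.
With a noise of rate $\exp(-\eps^{-a})$, the same bound holds at infinite time, for every $a<1/2$.
Far from equilibrium and without noise, a macroscopic density profile in a chain of length $N\le\exp(\eps^{-a})$ does not move before time $N^p$ if $4ap<1$.
The cause is the presence of rare steps in the random potential.
\end{abstract}

\section{Introduction}
A conserved quantity that is unevenly distributed in a solid is expected to flow according to a law of the form
\begin{equation*}
J\;=\;-\sigma\,\nabla\phi,
\end{equation*}
where $\phi$ is the conjugate thermodynamic potential. This is Fourier's law for the energy, and Fick's law for the number of particles.
To compute $\sigma$ from a Hamiltonian dynamics is not possible at present, but one may ask how it behaves near an integrable limit.

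The question is particularly delicate for a disordered chain of pinned oscillators.
If the forces are harmonic, all modes are localized and the chain is an insulator.
Simulations indicate that an anharmonicity of any size $\eps>0$ restores a positive conductivity \cite{dl}, and that this conductivity falls off very quickly with $\eps$ \cite{oph}.
Bernardin and Huveneers \cite{bh} proved that it is $\mathcal O(\lambda)$ in the presence of a noise of rate $\lambda\ge\eps$.
They conjectured that it is $\mathcal O(\eps)$ without noise, and mentioned, following \cite{oph}, that it might be as small as $\ed^{-c/\eps}$.

The most detailed theory is due to Basko \cite{basko}.
It deals with the disordered nonlinear Schr\"odinger chain, which is the rotating wave approximation of a weakly coupled chain of pinned oscillators, and which conserves both the energy and the total action.
When the coupling and the anharmonicity are of order $\eps$, formulas (3.4)--(3.7) in \cite{basko} predict that these quantities diffuse on all scales larger than a length $L_*$, with
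\begin{equation}\label{basko}
\sigma\;\approx\;\exp\big(-C\ln^3(1/\eps)\big),\qquad \ln L_*\;\approx\;C\ln^2(1/\eps).
\end{equation}
It is stressed there that this conductivity is larger than any stretched exponential, even though rare insulating regions are taken into account.
Simulations of a related chain were found to be compatible with this picture \cite{kumar}.

On the mathematical side, Huveneers \cite{huv} showed that the conductivity of weakly coupled disordered oscillators is smaller than any power of $\eps$, if it is measured at a time $\eps^{-n}$ or with a noise of rate $\eps^n$, with $n$ large.
Results of this type were later obtained for chains without disorder \cite{dh}, and for the disordered Klein-Gordon chain at fixed harmonic coupling \cite{dhp}.
Rare regions are known to produce subdiffusion if the anharmonicity is absent from a large fraction of the sites \cite{dho}, and in strongly disordered quantum chains \cite{dghp}.
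For classical chains that are anharmonic at every site, we know of no bound that goes below \eqref{basko}.

In this article we prove stretched exponential bounds on the transport of the action in the chain studied in \cite{basko}.
Theorem \ref{th:ham} bounds the Green-Kubo conductivity of the Hamiltonian dynamics at stretched exponential times.
Theorem \ref{th:noise} bounds it at infinite time when a very weak noise is added, and reaches the exponent $1/2$ that we believe to be optimal.
Theorem \ref{th:profile} shows that macroscopic profiles do not relax in chains much longer than $L_*$, during times much longer than \eqref{basko} allows.
This last statement involves neither noise nor linear response, and it disproves \eqref{basko} for the transport of the action.
No regularity of the disorder is needed: Bernoulli variables are allowed.

Two limitations should be stated at once.
First, as in \cite{huv,dh,dhp}, we do not control the limit $t\to\infty$ of the Green-Kubo formula in the absence of noise.
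Second, our bounds concern the action, and they require a small coupling.
They do not apply to the thermal conductivity at vanishing action current, nor to the chain of \cite{bh}; see Subsection \ref{sub:heur}.

The model, the results and some heuristics are presented in Section \ref{sec:model}.
The proofs rest on one observation. Instead of looking for regions without resonances, we use regions where the frequencies are almost constant on each side of a jump. We call them steps.
Section \ref{sec:poisson} shows that the current through a step is a time derivative, up to an error that is much smaller than the probability of the step.
This is a result of averaging over one fast frequency, in the tradition of \cite{nei,bg,adhh}; we derive it from a resolvent expansion of the kind introduced in classical mechanics by Nikolaev \cite{nik}.
In Section \ref{sec:upper}, upper bounds on the conductivity are deduced by treating the steps as bottlenecks, with the method of \cite{huv,dho}.
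Section \ref{sec:profile} deals with macroscopic profiles, and Section \ref{sec:lower} contains a lower bound obtained as in \cite{ber,bh}.

\section{Model and results}\label{sec:model}

\subsection{Model}
A state of a chain of $N\ge2$ oscillators is a point $\psi=(\psi_1,\dots,\psi_N)\in\mathbb C^N$. The action of oscillator $k$ is $I_k=|\psi_k|^2$.

\paragraph{The Hamiltonian.}
We take
\begin{equation*}
H\;=\;\sum_{k=1}^N\Big(\omega_kI_k+\frac\rho2I_k^2\Big)-\tau\sum_{k=1}^{N-1}\big(\bar\psi_k\psi_{k+1}+\psi_k\bar\psi_{k+1}\big),
\end{equation*}
under the following assumptions.
\begin{itemize}
\item The coupling and the anharmonicity satisfy $0<\tau\le\eps$ and $0\le\rho\le\eps$.
\item The frequencies $(\omega_k)_{k\ge1}$ are i.i.d.\ random variables in a bounded interval $[\omega_-,\omega_+]$, and they are not almost surely constant.
\end{itemize}
We fix $h\in[0,1]$ and $\Delta_0,c_0>0$ with the following property: for every $\delta\in(0,1]$, there exist $\nu_-,\nu_+\in[\omega_-,\omega_+]$ such that
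\begin{equation}\label{law}
\nu_+-\nu_-\;\ge\;\Delta_0,\qquad \mathsf P\big(|\omega_1-\nu_\pm|\le\delta\big)\;\ge\;c_0\,\delta^h .
\end{equation}
\emph{One can always take $h=1$.} Indeed, there are two disjoint compact intervals of positive probability in $[\omega_-,\omega_+]$, and each is covered by $\mathcal O(1/\delta)$ intervals of radius $\delta$ centered in it.
If the law has two atoms, one can take $h=0$.

\paragraph{The dynamics.}
With the bracket
\begin{equation*}
[f,g]\;=\;\sum_k\big(\partial_{\psi_k}f\,\partial_{\bar\psi_k}g-\partial_{\bar\psi_k}f\,\partial_{\psi_k}g\big),
\end{equation*}
the Hamiltonian dynamics is generated by $A=\ii[H,\cdot]$. The equations of motion are
\begin{equation*}
\ii\dot\psi_k\;=\;\omega_k\psi_k-\tau(\psi_{k-1}+\psi_{k+1})+\rho|\psi_k|^2\psi_k,\qquad\psi_0=\psi_{N+1}=0.
\end{equation*}
They conserve $H$, the total action and the Lebesgue measure.
In Theorem \ref{th:noise} only, we add a noise that redraws the phase of each oscillator uniformly, at rate $\lambda$. The generator is then
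\begin{equation*}
L\;=\;A+\lambda S,\qquad Sf\;=\;\sum_{k=1}^N(E_kf-f),
\end{equation*}
where $E_k$ is the average over the phase of $\psi_k$. The noise leaves each $I_k$ unchanged.
The state at time $t$ is denoted by $X^t$.
We say that a function is even if $f(\bar\psi)=f(\psi)$, and odd if $f(\bar\psi)=-f(\psi)$. The operator $A$ reverses parity, and $S$ preserves it.

\paragraph{Expectations.}
We fix $\beta\ge0$ and $\alpha\in\mathbb R$ with $\alpha+\beta\omega_->0$. A local Gibbs measure is a probability measure with density proportional to
\begin{equation}\label{gibbs}
\exp\Big(-\beta H-\sum_k\alpha_kI_k\Big),\qquad\text{where }\alpha_k\ge\alpha\text{ for all }k.
\end{equation}
The Gibbs measure $\mu$ corresponds to $\alpha_k=\alpha$. It is invariant under the Hamiltonian dynamics.
Since the noise does not conserve $H$, we take $\beta=0$ whenever $\lambda>0$; then $\mu$ is a product Gaussian measure, invariant under $L$.

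We always assume that $4\beta\eps\le\alpha+\beta\omega_-$. The density \eqref{gibbs} is then of the form $\ed^{-\Phi}$, with $\operatorname{Hess}\Phi\ge\kappa:=\alpha+\beta\omega_-$ on $\mathbb R^{2N}$.
For such a measure, the variance of $f$ is at most $\kappa^{-1}$ times the mean of $|\nabla f|^2$, and a $1$-Lipschitz function deviates from its mean by more than $s$ with probability at most $2\ed^{-\kappa s^2/2}$ (\cite{bgl}, Chapters 4 and 5).
Moreover $\psi_k$ has mean zero, by invariance under global rotations of the phases.
Hence there exists $K\ge1$, depending only on $\kappa$, such that under any local Gibbs measure
\begin{equation}\label{poincare}
\Var f\;\le\;K\,\mathcal E(f),\qquad\|\psi_k\|_{s}\;\le\;\sqrt{Ks}\quad(s\ge2).
\end{equation}
Here $f$ is any real polynomial, $\|\cdot\|_s$ is the $\mathrm L^s$ norm, and
\begin{equation*}
\mathcal E(f)\;=\;\sum_k\big(\|\partial_{\psi_k}f\|_2^2+\|\partial_{\bar\psi_k}f\|_2^2\big).
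\end{equation*}
These measures are invariant under $\psi\mapsto\bar\psi$, so odd functions have mean zero.

\paragraph{The current.}
The actions satisfy
\begin{equation}\label{continuity}
AI_k\;=\;j_{k-1}-j_k,\qquad j_k\;=\;2\tau\operatorname{Im}(\bar\psi_k\psi_{k+1}),
\end{equation}
with $j_0=j_N=0$. The currents $j_k$ are odd. We write $J_N=\sum_kj_k$ and $\mathcal J_N=J_N/\sqrt N$.

\subsection{Results}
Throughout, the constants $C,c,\eps_0\in(0,\infty)$ may depend on the law of the frequencies, on $\alpha$ and $\beta$, and on the exponents and the profile fixed in the statements. They never depend on $N,\eps,\tau,\rho,\lambda$ or $t$.

For the Hamiltonian dynamics, let
\begin{equation*}
\mathcal C(t)\;=\;\limsup_{N\to\infty}\;\mu\bigg(\Big(\int_0^t\mathcal J_N\circ X^s\,\dd s\Big)^2\bigg).
\end{equation*}
The Green-Kubo conductivity at time $t$ is $\mathcal C(t)/2t$.

\begin{theorem}\label{th:ham}
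Let $\lambda=0$, let $0<a<1/2$ and let $\gamma>4ha/(1+ha)$. For $\eps\le\eps_0$ and almost all frequencies,
\begin{equation}\label{main1}
\mathcal C(t)\;\le\;C\,t^{\gamma}\qquad\text{for all}\qquad2\le t\le\exp(\eps^{-a}).
\end{equation}
In particular, if $ha<1/3$, then $\mathcal C(t)/2t\le\exp(-c\eps^{-a})$ at $t=\exp(\eps^{-a})$. Moreover,
\begin{equation}\label{drude}
\limsup_{t\to\infty}\;\mathcal C(t)/t^2\;\le\;\exp(-c\,\eps^{-1/2}).
\end{equation}
\end{theorem}

\noindent\textbf{Remarks.}
1. Transport is thus subdiffusive up to stretched exponential times, and $\gamma$ can be made as small as we wish by decreasing $a$. The bound \eqref{drude} says that the ballistic part of the transport, if there is any, is stretched exponentially small.

\noindent
2. If the law has two atoms, every $a<1/2$ and every $\gamma>0$ are allowed. For two-valued frequencies, the non-resonance method breaks down (see Remark 1 after Theorem 2 in \cite{huv}).

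\medskip
In the presence of noise, we can send the time to infinity. Let
\begin{equation*}
\sigma_N(z)\;=\;\int_0^\infty\ed^{-zt}\,\mu\big(\mathcal J_N\cdot\ed^{tL}\mathcal J_N\big)\,\dd t\;=\;\mu\big(\mathcal J_N\cdot(z-L)^{-1}\mathcal J_N\big),\qquad z>0,
\end{equation*}
and define the upper and lower Green-Kubo conductivities by
\begin{equation*}
\overline\sigma\;=\;\limsup_{z\to0}\limsup_{N\to\infty}\sigma_N(z),\qquad\underline\sigma\;=\;\liminf_{z\to0}\liminf_{N\to\infty}\sigma_N(z).
\end{equation*}

\begin{theorem}\label{th:noise}
Let $\beta=0$, let $0<a<1/2$ and let $0<\gamma<1-2ha$. For $\eps\le\eps_0$ and almost all frequencies,
\begin{equation}\label{main2}
c\,\tau^2\lambda\;\le\;\underline\sigma\;\le\;\overline\sigma\;\le\;C\lambda^{\gamma}\qquad\text{for all}\qquad\exp(-\eps^{-a})\le\lambda\le1.
\end{equation}
Moreover, there exists $c_3>0$ such that, for $\lambda=\exp(-c_3\eps^{-1/2})$,
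\begin{equation}\label{endpoint}
\overline\sigma\;\le\;\exp\big(-c\,\eps^{-1/2}/\ln(1/\eps)\big).
\end{equation}
\end{theorem}

Finally, we leave equilibrium. Given a Lipschitz function $\varphi:[0,1]\to[\alpha,\infty)$, let $\mu_\varphi$ be the local Gibbs measure with $\alpha_k=\varphi(k/N)$. Let $\mu_\varphi^t$ be the law at time $t$ of the Hamiltonian dynamics started from $\mu_\varphi$.

\begin{theorem}\label{th:profile}
Let $\lambda=0$, and let $0<a<1/2$ and $p\ge1$ satisfy $4hap<1$. For $\eps\le\eps_0$ and $2\le N\le\exp(\eps^{-a})$, with probability at least $1-1/N$ on the frequencies,
\begin{equation*}
\sup_{0\le t\le N^p}\big\|\mu_\varphi^t-\mu_\varphi\big\|_{\mathrm{TV}}\;\le\;C\,N^{-c}.
\end{equation*}
\end{theorem}

\noindent\textbf{Remark.}
Since the bound is in total variation, neither the profile of the action nor that of the energy moves.
Take $\tau=\rho=\eps$, frequencies uniform in an interval, $\varphi$ non-constant, $p=3$, $a=1/13$ and $N=\lfloor\exp(\eps^{-a})\rfloor$.
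Then $N\gg L_*$, and \eqref{basko} predicts that the profile relaxes in a time $N^2\exp(C\ln^3(1/\eps))$.
The theorem shows that it is still intact at time $N^3\approx N^2\exp(\eps^{-1/13})$.

\medskip
\noindent\textbf{Proof of Theorems \ref{th:ham}, \ref{th:noise} and \ref{th:profile}.}
The main estimate is Lemma \ref{lem:poisson}, stated and proved in Section \ref{sec:poisson}.
Granting it, Section \ref{sec:upper} establishes Theorem \ref{th:ham} and the upper bounds in Theorem \ref{th:noise}, and Section \ref{sec:profile} establishes Theorem \ref{th:profile}.
The lower bound in \eqref{main2} is shown in Section \ref{sec:lower}. $\square$

\subsection{Heuristic comments}\label{sub:heur}
Nothing in this subsection is used in the proofs. We take $\tau=\rho=\eps$ and $h=1$.

The natural candidate for an insulating region is a region free of resonances.
But among $n$ frequencies, there is always a non-trivial combination with coefficients $0,\pm1$ of size $\mathcal O(n2^{-n})$.
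This is smaller than the nonlinear frequency shift as soon as $n$ exceeds a multiple of $\ln(1/\eps)$.
So no choice of the frequencies removes all resonances beyond this order, and this is the source of the logarithms in \eqref{basko}.

To block the action, however, it is enough to remove the resonances that carry action across one given bond.
Suppose that the $\ell$ frequencies on the left of this bond are within $\delta$ of $\nu_-$, and the $\ell$ frequencies on its right within $\delta$ of $\nu_+$.
Each half is then completely resonant, and presumably chaotic.
Yet moving one unit of action across the bond costs an energy of order one, while a rearrangement inside one half supplies an energy of order $\delta$ only.
A transfer thus requires either a process of order $n\approx1/\delta$, or the help of an oscillator outside the step, with amplitude $\eps^\ell$.
With $n=\eps^{-a}$ and $\ell=n/\ln(1/\eps)$, the amplitude of the leak is at most $\ed^{-n}$, and the probability of the step is
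\begin{equation*}
\delta^{2\ell}\;\approx\;\ed^{-2an}.
\end{equation*}
Such steps are rare, but not rare enough to be ignored.

We do not expect any region to do much better than $a=1/2$.
With probability $\exp(-C\eps^{-1/2})$, an oscillator has an action of order $\eps^{-1/2}$, and its frequency is shifted by $\eps^{1/2}$.
It can then supply an energy of order one through a process of order $\eps^{-1/2}$.
We thus conjecture that the conductivity of the Hamiltonian chain is $\exp(-\eps^{-1/2+o(1)})$.

The small part of the energy that is stored in the detunings and in the interactions is not blocked by a step.
It is therefore plausible that \eqref{basko} gives the correct thermal conductivity at vanishing action current, so that the two transport coefficients have completely different sizes.

\section{Upper bounds on the conductivity}\label{sec:upper}

\subsection{Steps}
Let
\begin{equation}\label{constants}
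c_1\;=\;\min\{1,\Delta_0/48\},\qquad c_2\;=\;\big(c_1/(19K)\big)^{1/2}.
\end{equation}
An integer $n$ is called admissible if $1\le n\le c_2\eps^{-1/2}$. For such an integer, we set
\begin{equation}\label{parameters}
\delta=c_1/n,\qquad\zeta=c_1/\eps,\qquad\ell=\lceil n/\ln\zeta\rceil,\qquad\Gamma=18Kn .
\end{equation}
Note that $\zeta\ge19$, so that $1\le\ell\le n$. Let $\nu_\pm$ be associated to $\delta$ by \eqref{law}.
The interval $\Lambda=\{x-\ell+1,\dots,x+\ell\}$ is a \emph{step centered at $x$} if
\begin{equation*}
|\omega_k-\nu_-|\le\delta\quad\text{for }x-\ell<k\le x,\qquad|\omega_k-\nu_+|\le\delta\quad\text{for }x<k\le x+\ell.
\end{equation*}
According to Lemma \ref{lem:poisson}, to each step contained in the chain correspond an even polynomial $u$, depending on the sites of $\Lambda$, and an odd polynomial $r$, depending on these sites and their two neighbors, such that
\begin{equation}\label{recall}
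j_x\;=\;-Au+r,\qquad\mathcal E(u)\le C,\qquad\mathcal E(r)\le Cn^2\ed^{-2n}.
\end{equation}

We divide the positive integers into consecutive blocks of $2\ell$ sites.
The blocks are steps independently of each other, with probability $P\ge(c_0\delta^h)^{2\ell}$.
Let $x_1<x_2<\dots$ be the centers of the blocks that are steps, let $x_0=0$, and let $D_i=x_i-x_{i-1}\ge\ell$.
For $i\ge2$, the variables $D_i/2\ell$ are i.i.d.\ and geometric, and the mean of $D_i$ is $D=2\ell/P$.
With $C_1=\max\{1,1/(c_0c_1^h)\}$ we have $D\le2\ell(C_1n^h)^{2\ell}$. Since $\ell\le n$ and $\ell\le1+n/\ln\zeta$, this gives
\begin{equation}\label{spacing}
D\;\le\;Cn^3\ed^{\theta n},\qquad\theta\;=\;\frac{2\ln(C_1n^h)}{\ln\zeta}.
\end{equation}
The following consequence of the definitions will be used several times. Given $a<1/2$, $b>0$ and $\theta_0>2ha$, if $\eps$ is small enough, then
\begin{equation}\label{theta}
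\text{every integer }1\le n\le b\,\eps^{-a}\text{ is admissible and satisfies }\theta\le\theta_0.
\end{equation}

Let $M$ be the number of the above steps that are contained in $\{1,\dots,N\}$.
The chain is divided into $M+1$ cells: $\{x_{i-1}+1,\dots,x_i\}$ for $i\le M$, and a last cell $\{x_M+1,\dots,N\}$, of length at most $D_{M+1}+\ell\le2D_{M+1}$.
For $i\ge2$ and $s\in\{2,3\}$, the mean of $D_i^s$ is at most $6D^s$. By the law of large numbers, $M/N\to1/D$ and
\begin{equation}\label{lln}
\limsup_{N\to\infty}\frac1N\sum_{i=1}^{M+1}D_i^s\;\le\;6D^{s-1},\qquad s=2,3,
\end{equation}
almost surely. Only countably many pairs $(n,\ell)$ occur, so a single null set suffices for all values of the parameters.

\subsection{Decomposition of the current}
By \eqref{continuity}, $j_k-j_{k'}=A(I_{k+1}+\dots+I_{k'})$ for $k<k'$.
We use this to replace each current by the current at the right end of its cell, which vanishes for the last cell. We find
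\begin{equation*}
J_N\;=\;\sum_{i=1}^MD_i\,j_{x_i}+AW,\qquad W=\sum_kw_kI_k,
\end{equation*}
where $w_k=k-x_{i-1}-1$ for $k$ in the $i$-th cell. Let $u_i,r_i$ be given by \eqref{recall} for the step centered at $x_i$. Then
\begin{equation}\label{decomposition}
J_N\;=\;-A(U-W)+R,\qquad U=\sum_{i=1}^MD_iu_i,\qquad R=\sum_{i=1}^MD_ir_i .
\end{equation}
The functions $U$ and $W$ are even, and $R$ is odd.
Each variable $\psi_k$ appears in at most one of the $u_i$ and in at most two of the $r_i$. Therefore
\begin{equation*}
\mathcal E(W)\le C\sum_{i\le M+1}D_i^3,\qquad\mathcal E(U)\le C\sum_{i\le M}D_i^2,\qquad\mathcal E(R)\le Cn^2\ed^{-2n}\sum_{i\le M}D_i^2.
\end{equation*}
Together with \eqref{poincare} and \eqref{lln}, this yields
\begin{equation}\label{three}
\begin{gathered}
\limsup_{N\to\infty}\frac{\Var(U-W)}N\le CD^2,\qquad\limsup_{N\to\infty}\frac{\mathcal E(U)}N\le CD,\\
\limsup_{N\to\infty}\frac{\|R\|_2^2}N\le CDn^2\ed^{-2n}.
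\end{gathered}
\end{equation}

\medskip
\noindent\textbf{Proof of Theorem \ref{th:ham}.}
We integrate \eqref{decomposition} along the flow. By the invariance of $\mu$,
\begin{equation*}
\Big\|\int_0^tJ_N\circ X^s\,\dd s\Big\|_2\;\le\;2\sqrt{\Var(U-W)}+t\,\|R\|_2.
\end{equation*}
Hence, by \eqref{three} and \eqref{spacing}, for every admissible $n$ and every $t>0$,
\begin{equation}\label{master1}
\mathcal C(t)\;\le\;Cn^6\big(\ed^{2\theta n}+t^2\ed^{(\theta-2)n}\big).
\end{equation}
Choose $\theta_0\in(2ha,2)$ such that $4\theta_0/(2+\theta_0)<\gamma$, which is possible by the assumption on $\gamma$.
For $2\le t\le\exp(\eps^{-a})$, take $n=\lceil2\ln t/(2+\theta_0)\rceil\le2\eps^{-a}$. By \eqref{theta} and \eqref{master1},
\begin{equation*}
\mathcal C(t)\;\le\;C(1+\ln t)^6\,t^{4\theta_0/(2+\theta_0)}\;\le\;Ct^\gamma .
\end{equation*}
This is \eqref{main1}. If $ha<1/3$, one may take $\gamma<1$, and the bound on $\mathcal C(t)/2t$ follows.
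To get \eqref{drude}, take $n=\lfloor c_2\eps^{-1/2}\rfloor$ in \eqref{master1}, and note that $\theta\le3/2$ for $\eps$ small enough. $\square$

\medskip
\noindent\textbf{Proof of the upper bounds in Theorem \ref{th:noise}.}
Let $\langle\cdot,\cdot\rangle$ be the scalar product in the real space $\mathrm L^2(\mu)$.
The operator $A$ is skew-adjoint, and its domain contains the polynomials.
The $E_k$ are commuting orthogonal projections. So $-S$ is bounded, its spectrum consists of non-negative integers, and its kernel consists of the functions of the actions.
These functions are even, hence $-S\ge1$ on the odd functions. We define
\begin{equation*}
B=z-\lambda S,\qquad\|f\|_+^2=\langle f,Bf\rangle,\qquad\|f\|_-^2=\langle f,B^{-1}f\rangle.
\end{equation*}
Let $v=(z-L)^{-1}\mathcal J_N$. Then
\begin{equation}\label{resolvent}
Bv-Av\;=\;\mathcal J_N,\qquad\sigma_N(z)\;=\;\langle v,\mathcal J_N\rangle\;=\;\|v\|_+^2.
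\end{equation}
We now derive one half of the usual variational formula (see \cite{set}).
Let $F=U-W-\mu(U-W)$. Since $F$ is even, $\langle\mathcal J_N,F\rangle=0$. By \eqref{decomposition} and \eqref{resolvent},
\begin{equation*}
\sqrt N\,\sigma_N(z)\;=\;\langle Av,F\rangle+\langle v,R\rangle\;=\;\langle Bv,F\rangle+\langle v,R\rangle\;\le\;\|v\|_+\big(\|F\|_++\|R\|_-\big).
\end{equation*}
Thus $N\sigma_N(z)\le2\|F\|_+^2+2\|R\|_-^2$.

As $R$ is odd, $\|R\|_-^2\le\|R\|_2^2/\lambda$. As $SW=0$,
\begin{equation*}
\|F\|_+^2\;=\;z\Var(U-W)+\lambda\sum_k\|U-E_kU\|_2^2\;\le\;z\Var(U-W)+C\lambda\,\mathcal E(U).
\end{equation*}
For the last inequality, note that $\|U-E_kU\|_2$ can only increase if $E_k$ is replaced by the full average over $\psi_k$, and apply the Gaussian Poincar\'e inequality in this variable.
We let $N\to\infty$ and then $z\to0$. By \eqref{three} and \eqref{spacing}, for every admissible $n$,
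\begin{equation}\label{master2}
\overline\sigma\;\le\;Cn^5\ed^{\theta n}\big(\lambda+\ed^{-2n}/\lambda\big).
\end{equation}
Choose $\theta_0\in(2ha,1-\gamma)$, and take $n=1+\lfloor\ln(1/\lambda)\rfloor\le2\eps^{-a}$. By \eqref{theta} and \eqref{master2},
\begin{equation*}
\overline\sigma\;\le\;C\big(1+\ln(1/\lambda)\big)^5\lambda^{1-\theta_0}\;\le\;C\lambda^\gamma .
\end{equation*}
For \eqref{endpoint}, choose $c_3\le c_2$ such that $C_1^2c_3^2\le c_1/\ed$, and take $n=\lfloor c_3\eps^{-1/2}\rfloor$.
Then $(C_1n^h)^2\le\zeta/\ed$, that is $\theta\le1-1/\ln\zeta$, and \eqref{master2} gives $\overline\sigma\le Cn^5\ed^{-n/\ln\zeta}$. $\square$

\section{Poisson equation across a step}\label{sec:poisson}
We keep the notations \eqref{constants} and \eqref{parameters}.

\begin{lemma}\label{lem:poisson}
Let $n$ be admissible, and let $\Lambda\subset\{1,\dots,N\}$ be a step centered at $x$.
There exist a real even polynomial $u$, depending on the sites of $\Lambda$, and a real odd polynomial $r$, depending on the sites at distance at most one from $\Lambda$, such that
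\begin{equation*}
j_x\;=\;-Au+r.
\end{equation*}
Under every local Gibbs measure,
\begin{equation*}
\|u\|_2\le12,\qquad\mathcal E(u)^{1/2}\le12,\qquad\mathcal E(r)^{1/2}\le Cn\,\ed^{-n}.
\end{equation*}
Moreover, $|u(\psi)|\le12$ whenever $I_k\le\Gamma$ for all $k\in\Lambda$.
\end{lemma}

\noindent\textbf{Remark.}
The lemma says that the total action on the right of $x$, corrected by $u$, is almost conserved. Nothing is assumed about the frequencies outside $\Lambda$.

\medskip
\noindent\textbf{Proof of Lemma \ref{lem:poisson}.}
We relabel the sites so that $x=0$ and $\Lambda=\{-\ell+1,\dots,\ell\}$. The proof takes the rest of this section.

\subsection{Identifying $u$: a formal conserved quantity}
Let $\mathcal P$ be the complex linear span of the monomials
\begin{equation*}
\mon\;=\;\prod_{k\in\Lambda}\psi_k^{e_k}\bar\psi_k^{e'_k}\qquad\text{with}\qquad\sum_ke_k=\sum_ke'_k=:d(\mon)\ge1,
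\end{equation*}
and let $\mathcal P_s$ be the span of those with $d(\mon)\le s$.
The space $\mathcal P$ is a Lie algebra for $[\cdot,\cdot]$, and we write $\ad f=[f,\cdot]$.
Since $[I_k,\mon]=(e'_k-e_k)\mon$, the total action of $\Lambda$ commutes with all of $\mathcal P$, and
\begin{equation*}
Q\;=\;I_1+\dots+I_\ell\qquad\text{satisfies}\qquad[Q,\mon]\;=\;q\,\mon,\quad q=\sum_{k=1}^\ell(e'_k-e_k)\in\mathbb Z.
\end{equation*}
We call $q$ the charge of $\mon$, and we denote by $\pi_q$ the projection on the monomials of charge $q$.

Let $H_\Lambda$ be the sum of the terms of $H$ that involve only sites of $\Lambda$, and let $\Delta=\nu_+-\nu_-$. Then $\Delta_0\le\Delta\le\omega_+-\omega_-$, and
\begin{equation*}
H_\Lambda\;=\;\nu_-\sum_{k\in\Lambda}I_k+\Delta\,(Q+V),
\end{equation*}
where
\begin{equation}\label{V}
\Delta\,V\;=\;\sum_{k\in\Lambda}\Big(\delta_kI_k+\frac\rho2I_k^2\Big)-\tau\sum_{k=-\ell+1}^{\ell-1}\big(\bar\psi_k\psi_{k+1}+\psi_k\bar\psi_{k+1}\big),\qquad|\delta_k|\le\delta.
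\end{equation}
The operator $\mathcal V=\ad V$ maps $\mathcal P_s$ into $\mathcal P_{s+1}$, and it changes the charge by at most one.

We work with formal power series in a variable $\xi$, with coefficients in $\mathcal P$, and we set $Y=Q+\xi V$.
The usual normal form procedure provides an automorphism $T$ of the Lie algebra $\mathcal P[[\xi]]$ such that
\begin{equation}\label{normalform}
Y\;=\;T(Q+Z),\qquad Z=\pi_0Z=\mathcal O(\xi).
\end{equation}
Indeed, suppose that a series $Q+\mathcal O(\xi)$ has only terms of charge zero up to order $s-1$, and let $f$ be its coefficient of order $s$.
Applying $\exp(\xi^s\ad\chi_s)$, with $\chi_s=\sum_{q\ne0}\pi_qf/q$, replaces $f$ by $f+[\chi_s,Q]=\pi_0f$ and does not affect the lower orders.
Starting from $Y$ and iterating, we get \eqref{normalform} with
\begin{equation*}
T\;=\;\lim_{s\to\infty}T_s,\qquad T_s\;=\;\exp(-\xi\ad\chi_1)\cdots\exp(-\xi^s\ad\chi_s),
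\end{equation*}
the limit being taken order by order. Differentiating this product, with $T_0$ the identity, we find
\begin{equation}\label{generator}
\partial_\xi T\;=\;(\ad g)\,T,\qquad g\;=\;-\sum_{s\ge1}s\,\xi^{s-1}T_{s-1}\chi_s .
\end{equation}

We define $u_s\in\mathcal P$ by
\begin{equation*}
\widetilde Q\;=\;TQ\;=\;Q+\sum_{s\ge1}\xi^su_s .
\end{equation*}
Since $[Y,\widetilde Q]=T[Q+Z,Q]=0$, we have $[Q,u_s]+[V,u_{s-1}]=0$ for $s\ge1$, with $u_0=Q$. Summing over $s\le n$ gives
\begin{equation}\label{truncated}
[Q+V,\,Q+u]\;=\;\mathcal Vu_n,\qquad\text{where}\qquad u\;=\;u_1+\dots+u_n.
\end{equation}

\subsection{A new expression for $u_s$}
For $z\in\mathbb C\setminus\mathbb Z$, let $G_z=(z-\ad Q)^{-1}=\sum_q(z-q)^{-1}\pi_q$. We show here that
\begin{equation}\label{contour}
u_s\;=\;-\frac1s\sum_{1\le|q|\le s}\frac q{2\pi\ii}\oint_{|z-q|=1/2}(G_z\mathcal V)^sQ\;\frac{\dd z}{z^2},\qquad s\ge1.
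\end{equation}
The point of this formula is that it no longer involves $T$, which will therefore not need to be estimated.
In the computation, all sums are finite at each order in $\xi$.

Let $\Pi_q=T\pi_qT^{-1}$ and $\mathcal Y=\ad Y$. Since $T$ is an automorphism,
\begin{equation*}
\ad\widetilde Q\;=\;\sum_qq\,\Pi_q,\qquad\mathcal Y\;=\;\sum_qT(q+\ad Z)\pi_qT^{-1}.
\end{equation*}
As $Z$ has charge zero, $\mathcal Y$ commutes with $\Pi_q$. As $Z=\mathcal O(\xi)$, it is invertible on the range of $\Pi_q$ when $q\ne0$.
Differentiating $Y=T(Q+Z)$ and $\widetilde Q=TQ$ by means of \eqref{generator}, we obtain
\begin{equation*}
V\;=\;-\mathcal Yg+T\partial_\xi Z,\qquad\partial_\xi\widetilde Q\;=\;[g,\widetilde Q]\;=\;-\sum_{q\ne0}q\,\Pi_qg.
\end{equation*}
Let $q\ne0$. The first identity gives $\Pi_qV=-\mathcal Y\Pi_qg$.
Moreover $\Pi_qY=0$ by \eqref{normalform}, that is $\xi\Pi_qV=-\Pi_qQ$.
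Hence $\xi\Pi_qg=\mathcal Y^{-1}\Pi_qQ$, and
\begin{equation}\label{derivative}
\xi\,\partial_\xi\widetilde Q\;=\;-\sum_{q\ne0}q\,\mathcal Y^{-1}\Pi_qQ.
\end{equation}

Next, for $z\notin\mathbb Z$, we expand the inverse of $z-\mathcal Y$ in two ways:
\begin{equation*}
(z-\mathcal Y)^{-1}\;=\;\sum_{q'}\sum_{s\ge0}\frac{T(\ad Z)^s\pi_{q'}T^{-1}}{(z-q')^{s+1}}\;=\;\sum_{s\ge0}\xi^s(G_z\mathcal V)^sG_z .
\end{equation*}
The first expansion and Cauchy's formula show that, for $q\ne0$,
\begin{equation*}
\frac1{2\pi\ii}\oint_{|z-q|=1/2}(z-\mathcal Y)^{-1}Q\,\frac{\dd z}z\;=\;\sum_{s\ge0}\frac{(-1)^s}{q^{s+1}}\,T(\ad Z)^s\pi_qT^{-1}Q\;=\;\mathcal Y^{-1}\Pi_qQ.
\end{equation*}
We insert the second expansion in this integral, use $G_zQ=Q/z$, and identify the coefficients of $\xi^s$ in \eqref{derivative}.
This gives \eqref{contour} with a sum over all $q\ne0$.
Since $\mathcal V$ changes the charge by at most one, $(G_z\mathcal V)^sQ$ has no pole at the integers $|q|>s$, and the corresponding terms vanish.

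\subsection{Exponential bounds}
Let $|k|_*=\min\{|k|,|k-1|\}$ be the distance from $k$ to the central bond.
For a monomial $\mon$, let $d_k=e_k+e'_k$ be its degree at site $k$, and let
\begin{equation*}
\Sigma(\mon)\;=\;\sum_{k\in\Lambda}d_k\,\zeta^{|k|_*}\;\ge\;2d(\mon).
\end{equation*}
We equip $\mathcal P$ with the norm
\begin{equation*}
\Big\|\sum_\mon f_\mon\,\mon\Big\|\;=\;\sum_\mon|f_\mon|\;\Gamma^{d(\mon)}\,\Sigma(\mon).
\end{equation*}
The factor $\Gamma^{d}$ accounts for the size of the actions, and $\Sigma$ measures the dependence on distant sites. We claim that
\begin{equation}\label{contraction}
\|\mathcal Vf\|\;\le\;\tfrac16\|f\|\qquad\text{for all }f\in\mathcal P_n.
\end{equation}
It suffices to consider a monomial $\mon$ with $d=d(\mon)\le n$. We write $\Sigma=\Sigma(\mon)$, and we examine the three types of terms in \eqref{V}.

The detunings multiply $\mon$ by $\sum_k\delta_k(e'_k-e_k)$. They contribute at most $2d\delta\,\|\mon\|$ to $\Delta\|\mathcal V\mon\|$.

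The quartic terms give $\rho\sum_k(e'_k-e_k)I_k\mon$. They contribute at most
\begin{equation*}
\rho\,\Gamma^{d+1}\sum_kd_k\big(\Sigma+2\zeta^{|k|_*}\big)\;=\;\rho\Gamma(2d+2)\,\|\mon\|.
\end{equation*}

For the coupling terms, we have
\begin{equation}\label{hop}
\ad\big(\bar\psi_k\psi_{k'}+\psi_k\bar\psi_{k'}\big)\;=\;\bar\psi_k\partial_{\bar\psi_{k'}}+\bar\psi_{k'}\partial_{\bar\psi_k}-\psi_k\partial_{\psi_{k'}}-\psi_{k'}\partial_{\psi_k}.
\end{equation}
So each of the $d_k$ factors of $\mon$ at site $k$ is moved to one of at most two neighboring sites, and such a move increases $\Sigma$ by at most $\zeta^{|k|_*+1}$. These terms contribute at most
\begin{equation*}
2\tau\,\Gamma^d\sum_kd_k\big(\Sigma+\zeta^{|k|_*+1}\big)\;=\;2\tau(2d+\zeta)\,\|\mon\|.
\end{equation*}

Adding the three contributions and using \eqref{constants} and \eqref{parameters}, we get
\begin{equation*}
\frac{\|\mathcal V\mon\|}{\|\mon\|}\;\le\;\frac{2c_1+72Kn^2\eps+4n\eps+2c_1}{\Delta_0}\;\le\;\frac{4c_1+76Kc_2^2}{\Delta_0}\;=\;\frac{8c_1}{\Delta_0}\;\le\;\frac16 ,
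\end{equation*}
which is \eqref{contraction}.

Only the coupling across the central bond contributes to $\mathcal VQ$. Hence $\mathcal VQ\in\mathcal P_1$, and
\begin{equation*}
\|\mathcal VQ\|\;=\;4\tau\Gamma/\Delta\;\le\;72Kc_2^2/\Delta_0\;\le\;1 .
\end{equation*}
On the circles in \eqref{contour}, the operator $G_z$ has norm at most $2$, and $|q/z^2|\le4$.
Thus, for $1\le s\le n$, we have $(G_z\mathcal V)^sQ\in\mathcal P_s$ and $\|(G_z\mathcal V)^sQ\|\le2^s6^{1-s}$.
There are $2s$ circles, each of radius $1/2$. We conclude that $u_s\in\mathcal P_s$, and that
\begin{equation}\label{bounds}
\|u_s\|\;\le\;24\cdot3^{-s},\qquad\|u\|\;\le\;12,\qquad\|\mathcal Vu_n\|\;\le\;4\cdot3^{-n}.
\end{equation}

\subsection{Concluding the proof of Lemma \ref{lem:poisson}}
Let $H_\partial$ be the sum of the (at most two) coupling terms of $H$ that join $\Lambda$ to its complement.
Then $Au=\ii[H_\Lambda,u]+\ii[H_\partial,u]$. Moreover $\ii[H_\Lambda,Q]=j_0$, the current across the central bond. By \eqref{truncated},
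\begin{equation}\label{rest}
r\;:=\;j_0+Au\;=\;\ii\Delta\,\mathcal Vu_n+\ii[H_\partial,u].
\end{equation}

Fix a local Gibbs measure. By H\"older's inequality and \eqref{poincare}, a product of $s\le2n+2$ variables $\psi_k$ or $\bar\psi_k$ has $\mathrm L^2$ norm at most $(2Ks)^{s/2}\le\Gamma^{s/2}$.
Therefore, for a monomial of total degree $2d\le2n+2$, supported anywhere in the chain,
\begin{equation}\label{monomial}
\|\mon\|_2\;\le\;\Gamma^d,\qquad\mathcal E(\mon)^{1/2}\;\le\;2d\,\Gamma^d.
\end{equation}
Since $\mathcal E^{1/2}$ is a seminorm, $\|f\|_2$ and $\mathcal E(f)^{1/2}$ are at most $\|f\|$ for all $f\in\mathcal P_{n+1}$.
Clearly also $|f(\psi)|\le\|f\|$ if $I_k\le\Gamma$ on $\Lambda$.
With \eqref{bounds}, this proves all the bounds on $u$, and it shows that the first term in \eqref{rest} contributes at most $C3^{-n}$ to $\mathcal E(r)^{1/2}$.

Consider the second term. By \eqref{hop}, $[H_\partial,\mon]$ is a sum of at most
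\begin{equation*}
d_{-\ell+1}+d_\ell\;\le\;\zeta^{1-\ell}\,\Sigma(\mon)
\end{equation*}
monomials of the same degree as $\mon$, with coefficients $\pm\tau$. Using \eqref{monomial}, $\tau\zeta\le1$ and the definition of $\ell$, we find
\begin{equation*}
\mathcal E\big([H_\partial,u]\big)^{1/2}\;\le\;2n\,\tau\,\zeta^{1-\ell}\,\|u\|\;\le\;24\,n\,\zeta^{-\ell}\;\le\;24\,n\,\ed^{-n}.
\end{equation*}

Finally, we replace $u$ by the even part of its real part, and $r$ by the odd part of its real part.
The identity $r=j_0+Au$ remains true, because $j_0$ is real and odd, and $A$ is real and reverses parity.
None of the quantities that we have bounded increases. $\square$

\section{Persistence of macroscopic profiles}\label{sec:profile}
We prove Theorem \ref{th:profile} by constructing an almost invariant density close to that of $\mu_\varphi$.

\medskip
\noindent\textbf{Proof of Theorem \ref{th:profile}.}
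Choose $p'>p$ and $\theta_0>2ha$ such that $p'\theta_0<1/2$, and let $n=\lceil p'\ln N\rceil$.
Then $N\le\ed^n$, and \eqref{theta} applies. We use the steps and the cells of Section \ref{sec:upper}.

Let $m=\lceil2\ln N/P\rceil$. A given run of $m$ consecutive blocks contains no step with probability at most $N^{-2}$.
So, with probability at least $1-1/N$, each such run starting at one of the first $N$ blocks contains a step. We work on this event.
By \eqref{spacing}, all the cells then have length at most
\begin{equation}\label{Dstar}
D_*\;:=\;3\ell m\;\le\;CD\ln N\;\le\;C(\ln N)^4N^{p'\theta_0}.
\end{equation}

\textbf{First step: a piecewise constant profile.}
Let $\tilde\alpha_k=\varphi(x_{i-1}/N)$ for $k$ in the $i$-th cell, and let $\tilde\mu$ be the corresponding local Gibbs measure.
Denote by $f_\varphi$ and $\tilde f$ the Lebesgue densities of $\mu_\varphi$ and $\tilde\mu$, and let $W=\sum_k(\tilde\alpha_k-\alpha_k)I_k$.
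For $0\le y\le1$, the probability density $f_y$ proportional to $\ed^{-yW}f_\varphi$ is a local Gibbs density.
Its derivative in $y$ is $-f_y$ times the function $W$ centered under $f_y$. By \eqref{poincare},
\begin{equation}\label{step1}
\|\tilde f-f_\varphi\|_{\mathrm L^1(\dd\psi)}\;\le\;\int_0^1\sqrt{\Var_{f_y}W}\,\dd y\;\le\;C\Big(\sum_k(\tilde\alpha_k-\alpha_k)^2\Big)^{1/2}\;\le\;\frac{CD_*}{\sqrt N}.
\end{equation}
For $i\le M$, let $s_i=\varphi(x_i/N)-\varphi(x_{i-1}/N)$ be the jump of $\tilde\alpha$ at the center of the $i$-th step.
If $C_\varphi$ is the Lipschitz constant of $\varphi$, then $\sum_i|s_i|\le C_\varphi$ and $\sum_is_i^2\le C_\varphi^2D_*/N$. By \eqref{continuity},
\begin{equation*}
A\tilde f\;=\;-\tilde f\,\sum_is_i\,j_{x_i}.
\end{equation*}

\textbf{Second step: correction at the steps.}
From now on, norms with an index $2$ refer to $\tilde\mu$. With $u_i,r_i$ given by Lemma \ref{lem:poisson}, let
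\begin{equation*}
U\;=\;\sum_is_i\big(u_i-\tilde\mu(u_i)\big),\qquad f\;=\;\tilde f\,\ed^{-U}\chi(U),
\end{equation*}
where $\chi$ is a fixed smooth function with compact support, equal to $1$ on a neighborhood of $[-24C_\varphi,24C_\varphi]$.
The function $y\mapsto\ed^{-y}\chi(y)$ is Lipschitz and equals $1$ at the origin, and the $u_i$ depend on disjoint sets of sites. So, by \eqref{poincare},
\begin{equation}\label{step2}
\|f-\tilde f\|_{\mathrm L^1(\dd\psi)}\;\le\;C\|U\|_2\;\le\;C\Big(\sum_is_i^2\Big)^{1/2}\;\le\;\frac{CD_*}{\sqrt N}.
\end{equation}
Since $j_{x_i}+Au_i=r_i$, we have
\begin{equation*}
Af\;=\;\tilde f\,\ed^{-U}\Big(-\chi(U)\sum_is_ir_i+\chi'(U)\sum_is_i(r_i-j_{x_i})\Big).
\end{equation*}
The $r_i$ are odd, so $\|r_i\|_2\le Cn\ed^{-n}$ by \eqref{poincare} and Lemma \ref{lem:poisson}. Also $\|j_{x_i}\|_2\le C$.
If all the actions are at most $\Gamma$, then $|U|\le24C_\varphi$, and so $\chi'(U)=0$.
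By Markov's inequality and \eqref{poincare} with $s=6n$,
\begin{equation*}
\tilde\mu\big(\max_kI_k>\Gamma\big)\;\le\;N\,(6Kn/\Gamma)^{3n}\;=\;N\,3^{-3n}\;\le\;\ed^{-2n}.
\end{equation*}
The Cauchy-Schwarz inequality now gives
\begin{equation}\label{step3}
\|Af\|_{\mathrm L^1(\dd\psi)}\;\le\;Cn\,\ed^{-n}\;\le\;C(\ln N)\,N^{-p'}.
\end{equation}

The flow preserves the Lebesgue measure, and $\mu_\varphi^t$ has density $f_\varphi\circ X^{-t}$. Therefore
\begin{equation*}
\|f_\varphi\circ X^{-t}-f_\varphi\|_{\mathrm L^1(\dd\psi)}\;\le\;2\|f-f_\varphi\|_{\mathrm L^1(\dd\psi)}+t\,\|Af\|_{\mathrm L^1(\dd\psi)}.
\end{equation*}
For $t\le N^p$, by \eqref{Dstar}--\eqref{step3}, the right hand side is at most
\begin{equation*}
C(\ln N)^4\big(N^{p'\theta_0-1/2}+N^{p-p'}\big),
\end{equation*}
and both exponents are negative. $\square$

\section{Lower bound in the presence of noise}\label{sec:lower}
Let $\beta=0$ and $0<\lambda\le1$. We use the current as a test function in the other half of the variational formula, following the method of \cite{ber,bh}.

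\medskip
\noindent\textbf{Proof of the lower bound in \eqref{main2}.}
Taking the scalar product of \eqref{resolvent} with $\mathcal J_N$, we obtain
\begin{equation}\label{lower}
\|\mathcal J_N\|_2^2\;=\;\langle v,B\mathcal J_N\rangle+\langle v,A\mathcal J_N\rangle\;\le\;\sqrt{\sigma_N(z)}\,\big(\|\mathcal J_N\|_++\|A\mathcal J_N\|_-\big).
\end{equation}
The currents $j_k$ are mutually orthogonal, and $-Sj_k=2j_k$. Hence
\begin{equation*}
\|\mathcal J_N\|_2^2\;=\;\frac{2\tau^2}{\alpha^2}\,\frac{N-1}N,\qquad\|\mathcal J_N\|_+^2\;=\;(z+2\lambda)\|\mathcal J_N\|_2^2.
\end{equation*}
From the equations of motion, after summing the telescopic terms,
\begin{equation*}
AJ_N\;=\;2\tau^2(I_1-I_N)+2\tau\sum_{k=1}^{N-1}\big(\omega_k-\omega_{k+1}+\rho(I_k-I_{k+1})\big)\operatorname{Re}(\bar\psi_k\psi_{k+1}).
\end{equation*}
The first term is in the kernel of $S$. The terms of the sum are mutually orthogonal eigenfunctions of $-S$ with eigenvalue $2$. So
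\begin{equation*}
\|A\mathcal J_N\|_-^2\;\le\;\frac{C\tau^4}{zN}+\frac{C\tau^2}{z+2\lambda}.
\end{equation*}
Inserting these bounds in \eqref{lower}, and letting $N\to\infty$ and then $z\to0$, we conclude that
\begin{equation*}
\underline\sigma\;\ge\;\frac{c\,\tau^2}{\lambda+1/\lambda}\;\ge\;\frac c2\,\tau^2\lambda.\qquad\square
\end{equation*}

\end{document}
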